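\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{ques}{Question}

\newcommand{\FS}{\mathrm{FS}}
\newcommand{\FF}{\mathrm{FF}}
\newcommand{\ZS}{\mathcal{Z}\mathrm{S}}
\newcommand{\ZF}{\mathcal{Z}\mathrm{F}}
\newcommand{\ZA}{\mathcal{ZA}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\HT}{\mathrm{HT}}
\newcommand{\rk}{\mathrm{rk}}

\begin{document}
\title[N\"obeling boundaries for free products]{N\"obeling boundaries for free factor graphs of free products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a free product of $n\geq 4$ finitely generated infinite groups. We prove that the Gromov boundaries of the relative free factor graph and of the relative cyclic splitting graph of $G$ are homeomorphic to the N\"obeling space of dimension $n-3$.
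\end{abstract}
\maketitle

\section{Introduction}

Much of what is known about mapping class groups and automorphism groups of free groups comes from their actions on Gromov hyperbolic graphs. These graphs are not locally finite, and the topology of their boundaries is hard to determine. For the curve graph, the boundary is the space of ending laminations. It is connected and locally path-connected outside of low complexity, by work of Leininger--Schleimer \cite{LS} and Gabai \cite{Gab09}. For the sphere with $m+4$ punctures it is the \emph{$m$--dimensional N\"obeling space}, that is, the set of points in $\mathbb{R}^{2m+1}$ with at most $m$ rational coordinates. This is due to Hensel--Przytycki \cite{HP} for $m=1$ and to Gabai \cite{Gab14} in general.

Far less is known for free factor graphs. For the free group $F_N$ the boundary is a space of arational trees \cite{BR,Ham}, and it has finite dimension \cite{BHW}. Bestvina, Chaika and Hensel \cite{BCH} proved that it is path-connected and locally path-connected if $N\geq 18$. They ask whether it is highly connected, and whether it has a topological model. Wright \cite[Question~1.8]{Wri} asks when it is linearly connected.

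In this article we answer these questions for the free factor graph of a free product
\[ G=A_1\ast\dots\ast A_n \]
of infinite groups, taken relative to the factors $A_i$. If all $A_i$ are cyclic, this is the free factor graph associated to the group of pure symmetric outer automorphisms of $F_n$. If all $A_i$ are one-ended, it is the one associated to $\mathrm{Out}(G)$. It is the third in a sequence of four hyperbolic graphs
\[ \FS\to\ZS\to\FF\to\ZF, \]
namely the free splitting graph, the cyclic splitting graph, the free factor graph and the $\mathcal{Z}$--factor graph \cite{HM,Hor16,GH}. Horbez \cite{Hor16} and Guirardel--Horbez \cite{GH} describe the last three boundaries as quotients of spaces of $\mathbb{R}$--trees, and \cite{Hor16} bounds the cohomological dimension of $\partial\ZS$. We determine the homeomorphism type of these three boundaries.

\begin{thm}\label{thm:main}
Let $n\geq4$, and let $A_1,\dots,A_n$ be finitely generated infinite groups. Then each of $\partial\FF$, $\partial\ZS$ and $\partial\ZF$ is homeomorphic to the N\"obeling space of dimension $n-3$.
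\end{thm}

In particular, these spaces are homeomorphic to the ending lamination space of the sphere with $n+1$ punctures, and $n$ is a quasi-isometry invariant of each of the three graphs. To our knowledge, this is the first topological model for a boundary of a free factor graph which has positive dimension. The connectivity part of the theorem holds in a quantitative form, and for all four graphs.

\begin{thm}\label{thm:conn}
Let $G$ be as in Theorem~\ref{thm:main}, let $\GG$ be any of $\FS,\ZS,\FF,\ZF$, and fix a visual metric on $\partial\GG$. There is a number $\lambda$ so that for $0\leq k\leq n-4$, every continuous map $g:S^k\to\partial\GG$ extends to a continuous map on $B^{k+1}$ whose image has diameter at most $\lambda\operatorname{diam}g(S^k)$.
\end{thm}

\subsection*{Proof Strategy and Outline}
We work in the complex $Q$ of McCullough and Miller \cite{MM}, which has dimension $n-2$. A vertex of $Q$ remembers only one thing about a $G$--tree: which fixed points of conjugates of the $A_i$ lie between which others. Section~\ref{sec:trees} shows that as long as suitable relations of this kind are preserved, one cannot move far back towards the basepoint in $\GG$.

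The main step is Theorem~\ref{thm:sep} in Section~\ref{sec:sep}. It says that a complex of dimension $n-3$ in $Q$ can be deformed, without losing the prescribed relations, until the minimal subtree of a given free factor is cut by a fixed point which does not belong to that factor. The relations forbid only finitely many folds at each vertex, and the $A_i$ are infinite, so most folds remain available. The proof is a Morse theory argument, of the kind used in \cite{HV,BF,BMMM}.

In Section~\ref{sec:push} we apply this step to all free factors in turn, and obtain a map to the boundary in the limit. Improving a map infinitely often while retaining earlier conditions is a method of Gabai \cite{Gab09,Gab14}, also used in \cite{BCH}. Gromov products are used to obtain continuity of such infinite constructions in \cite{CH,BCH,Wri}.

Section~\ref{sec:conn} deduces Theorem~\ref{thm:conn}. Section~\ref{sec:dim} bounds the dimension and proves Theorem~\ref{thm:main}. It first shows that the dimension is finite, by a stratification modelled on that of Bestvina--Horbez--Wade \cite{BHW}, and then compares it with the dimension of $Q$, in the spirit of Bestvina--Mess \cite{BM}.

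\subsection*{Further Questions}
Our results do not cover the absolute free factor graph of $F_N$, since we use that $G$ is generated by the $A_i$. Two other cases remain open as well.

\begin{ques}
Is $\partial\FS$ also the N\"obeling space of dimension $n-3$?
\end{ques}
Section~\ref{sec:dim} relies on a description of the boundary by $\mathbb{R}$--trees, and there is no such description of $\partial\FS$; see the introduction of \cite{GH}.

\begin{ques}
Does Theorem~\ref{thm:main} hold if the $A_i$ are finite?
\end{ques}
In that case finitely many relations can forbid all folds at a vertex.

\section{Trees and hypertrees}\label{sec:trees}

Throughout, $G$ is as in Theorem~\ref{thm:main}, and $\GG$ is one of the four graphs, with metric $d$. The letter $C$ denotes constants which depend only on the decomposition of $G$, and which may change from line to line.

\subsection{Outer space and the four graphs}
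Let $P$ be the set of conjugates of the $A_i$. We think of its elements as points, and write $G_v$ for the subgroup $v\in P$. It is the stabiliser of $v$ under conjugation. The \emph{type} of a conjugate of $A_i$ is $i$. Subgroups and elements of the $G_v$ are called \emph{peripheral}. A \emph{basis} is a tuple $(z_1,\dots,z_n)$, with $z_i$ of type $i$, so that $G=G_{z_1}\ast\dots\ast G_{z_n}$.

All trees carry a minimal nontrivial action of $G$ in which each $G_v$ fixes a point. Since the $G_v$ generate $G$, the quotient graph of a simplicial tree is a tree. A \emph{free splitting} is a simplicial tree with trivial edge stabilisers, and a \emph{proper free factor} is a nonperipheral vertex stabiliser of a free splitting. Thus a proper free factor has the form $B=\ast_{j\in J}G_{z_j}$ for some basis and some set $J=J(B)$ of types, with $2\leq|J|\leq n-1$. For any subgroup $B$ put $P_B=\{v: G_v\subset B\}$.

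The \emph{outer space} $\OO$ of \cite{GL07} consists of the metric free splittings which are \emph{relatively free}, meaning that all point stabilisers are peripheral. Its closure $\overline{\OO}$ consists of the very small trees, and is compact up to scaling \cite{Hor17}. In a tree $T\in\overline\OO$, all nontrivial elements of $G_v$ have the same unique fixed point, which we also call $v$. This gives a pseudometric $d_T$ on $P$.

For distinct $x,y\in P$ fix an element $g_{xy}=ab$ with $1\neq a\in G_x$ and $1\neq b\in G_y$. Its translation length is $2d_T(x,y)$, and if this is positive then its axis contains $[x,y]$. Conversely, $d_T$ determines all translation lengths continuously. So convergence in $\overline\OO$ is pointwise convergence of $d_T$. We say that a triple $(u,v,w)\in P^3$ \emph{holds} in $T$ if $v\in[u,w]$. This is a closed condition.

The vertices of $\FS$ are the free splittings, and two are adjacent if they are \emph{compatible}, that is, have a common refinement. The graph $\ZS$ is defined in the same way, but also allows nonperipheral cyclic edge groups. The graphs $\FF$ and $\ZF$ are obtained from $\FS$ and $\ZS$ by also joining any two splittings with a common nonperipheral elliptic element. We regard trees in $\OO$ as vertices of all four graphs.

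An equivariant map of trees is a \emph{morphism} if every segment is a finite union of subsegments on which it is isometric. It is \emph{optimal} if every point is interior to such a subsegment. An \emph{optimal folding path} is a continuous family of trees, with compatible morphisms, through which an optimal morphism factors.

\begin{thm}[{\cite{HM}, \cite[Section~2]{Hor16}, \cite{GH}}]\label{thm:graphs}
The four graphs are hyperbolic. The natural maps $\FS\to\ZS\to\FF\to\ZF$ are coarsely Lipschitz, coarsely surjective and coarsely alignment-preserving. An optimal folding path between two trees in $\OO$ is a uniform unparametrised quasigeodesic in $\FS$. Hence it stays within distance $C$ of a geodesic between its endpoints in $\GG$.
\end{thm}

A tree in $\overline\OO\setminus\OO$ is \emph{arational} if every proper free factor acts simplicially and relatively freely on its minimal subtree. A tree is \emph{mixing} if every segment is covered by finitely many translates of any nondegenerate segment.

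\begin{thm}[{\cite[Theorem~0.1, Sections~5 and~7]{Hor16}, \cite[Theorems~3 and~4]{GH}}]\label{thm:bdry}
There is a set $\ZA\subset\overline\OO$ and a continuous surjection $\partial:\ZA\to\partial\ZS$, both invariant under scaling, with the following properties.
\begin{enumerate}[i)]
\item If $T_k\in\OO$ converge to $T\in\ZA$, then they converge to $\partial T$ in $\ZS$.
\item A tree in $\overline\OO$ which is compatible with $T\in\ZA$ lies in the same fibre of $\partial$ as $T$. Every fibre contains a mixing tree, onto which all trees in the fibre have equivariant alignment-preserving maps.
\item Up to scaling, $\partial$ is closed with compact fibres. So if $\partial T_k\to\xi$, then every projective accumulation point of the $T_k$ lies in the fibre over $\xi$.
\item The boundaries $\partial\FF$ and $\partial\ZF$ are the subspaces of $\partial\ZS$ given by the arational trees and by the relatively free arational trees, respectively. For such $T$, part i) holds in the corresponding graph.
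\end{enumerate}
\end{thm}

\subsection{Hypertrees}
A \emph{hypertree} $D$ on a set $V$ is a collection of subsets with at least two elements, called \emph{blocks}, so that the bipartite incidence graph $T_D$ of points and blocks is a tree. The blocks containing $v$ are the \emph{legs} at $v$. A point $v$ \emph{separates} a subset of $V$ if that subset meets two components of $T_D\setminus\{v\}$.

We write $D\leq D'$ if every block of $D$ lies in a block of $D'$. Equivalently, a point which separates two points in $D'$ also separates them in $D$. For finite $V$ we denote this poset by $\HT(V)$. If $D\in\HT(V)$ has $b$ blocks, and $c_v$ legs at $v$, then counting the edges of $T_D$ gives
\begin{equation}\label{eq:count}
\sum_{v\in V}(c_v-1)=b-1,\qquad \sum_{H\in D}(|H|-2)=|V|-1-b.
\end{equation}

\begin{defin}
Let $Q$ be the poset of $G$--invariant hypertrees on $P$ for which $G$ acts freely on the blocks.
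\end{defin}

For $D\in Q$ the tree $T_D$, with edges of length one, lies in $\OO$. Its quotient is the incidence graph of a hypertree $\bar D$ on the set of types. Conversely, $T\in\OO$ defines $D(T)\in Q$, whose blocks are the boundaries of the components of $T\setminus P$. The number of blocks of $\bar D$ lies between $1$ and $n-1$, so the geometric realisation $|Q|$ has dimension $n-2$. For $y\in|Q|$ let $D(y)$ be the largest vertex of the open simplex containing $y$. We regard $D$ and $y$ as the vertices $T_D$ and $T_{D(y)}$ of $\GG$.

One goes down in $Q$ by replacing blocks with hypertrees, and up by merging legs; compare \cite{MM}. More precisely,
\begin{equation}\label{eq:intervals}
Q_{\leq D}=\prod_{H\in\bar D}\HT(H),\qquad Q_{\geq D}=\prod_v\Pi_v .
\end{equation}
Here $v$ runs over one point of each type, and $\Pi_v$ is the poset of $G_v$--invariant partitions of the legs at $v$ in which each class meets each $G_v$--orbit at most once. Indeed, merging legs according to such partitions folds $T_D$ onto a tree. A resulting block is a connected union of old blocks, which projects to $\bar D$ locally injectively and hence injectively. So its stabiliser is trivial. The same formulas hold in $\HT(V)$, with trivial groups in place of the $G_v$.

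Let $\OO_D=\{T\in\OO:D(T)\leq D\}$, which is closed in $\OO$. A tree in $\OO_D$ is obtained by equivariantly choosing a tree metric on each block of $D$, and gluing the resulting finite trees along $P$.

\begin{lem}\label{lem:OD}
The set $\OO_D$ is contractible, and has diameter at most $C$ in $\GG$.
\end{lem}
\begin{proof}
The homotopy $(1-t)d_T+t\,d_{T_D}$ rescales the finite trees and adds pendant edges to them, so it contracts $\OO_D$. For the second claim we may assume that $D$ is maximal, so that its blocks are the translates of a basis. Then $\OO_D$ contains finitely many trees up to equivariant homeomorphism. Any two bases differ by an automorphism of $G$, which acts isometrically on $\GG$.
\end{proof}

In particular, comparable elements of $Q$ are within distance $C$ of each other, and $Q$ is coarsely dense in $\GG$.

\subsection{Constraints and Gromov products}
A \emph{constraint} is a $G$--invariant set $\Phi$ of triples of distinct points of $P$. A tree \emph{satisfies} $\Phi$ if all these triples hold in it. Let $Q(\Phi)$ be the set of $D\in Q$ so that $T_D$ satisfies $\Phi$. It is closed under going down.

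For $D\in Q(\Phi)$, a triple $(u,v,w)\in\Phi$ determines a \emph{forbidden pair} of legs at $v$, namely those leading to $u$ and to $w$. An element above $D$ lies in $Q(\Phi)$ exactly if it merges no forbidden pair. We call $\Phi$ \emph{tame} if every $D\in Q(\Phi)$ has finitely many orbits of forbidden pairs. Finite unions of tame constraints are tame.

\begin{defin}
A \emph{test subgroup} is a proper free factor, or a cyclic group generated by a nonperipheral element. For a test subgroup $B$, let $Z(D,B)$ be the set of points of $P$ in the minimal $B$--invariant subtree of $T_D$. Let $\Psi(D,B)$ consist of all translates of those triples $(u,v,w)$ of distinct points of $Z(D,B)$ which hold in $T_D$ and have $v\notin P_B$.
\end{defin}

\begin{lem}\label{lem:tame}
The constraint $\Psi(D,B)$ is tame. If $T_{D'}$ satisfies it, for example if $D'\leq D$, then $\Psi(D,B)\subset\Psi(D',B)$.
\end{lem}
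\begin{proof}
The group $B$ is finitely generated, so $Z=Z(D,B)$ consists of finitely many $B$--orbits, and $B$ acts cocompactly on the subtree spanned by $Z$ in any $T_{D'}$. A point $v\in Z\setminus P_B$ has trivial stabiliser in $B$, and hence finite valence in that subtree. This proves tameness.

Each such $v$ is the middle point of a triple in $\Psi(D,B)$ whose outer points lie in $P_B$ if $B$ is a free factor, and are $g^{-1}v,gv$ if $B=\langle g\rangle$. So if $T_{D'}$ satisfies $\Psi(D,B)$, then $Z\subset Z(D',B)$. The inclusion follows.
\end{proof}

Suppose that $d_T$ is a metric on $P$, where $T\in\overline\OO$. Let $D\ast T\in\OO_D$ be the tree given by restricting $d_T$ to the blocks of $D$. There is a natural morphism $D\ast T\to T$, and
\begin{equation}\label{eq:star}
d_{D\ast T}(x,y)=d_T(x,y)\quad\text{if $T$ satisfies }\Psi(D,\langle g_{xy}\rangle),
\end{equation}
because the points of $P$ on the segment $[x,y]$ of $T_D$ then lie in the same order on the segment $[x,y]$ of $T$.

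The \emph{star} of a basis $(z_1,\dots,z_n)$ is the minimal element $o\in Q$ whose blocks are the translates of the pairs $\{z_1,z_i\}$. For $T\in\OO$, the morphism $o\ast T\to T$ is optimal: it is isometric on edges, and no edge is folded with a translate of itself under a vertex group. We fix one star $o$ as the basepoint for all Gromov products $(\,\cdot\,)$.

\begin{lem}\label{lem:align}
If $T_{D'}$ satisfies $\Psi(D,\langle g_{z_1z_i}\rangle)$ for $i=2,\dots,n$, then
\[ (D\cdot D')\geq d(o,D)-C. \]
\end{lem}
\begin{proof}
Put $T=T_{D'}$. By \eqref{eq:star} we have $o\ast(D\ast T)=o\ast T$, so the optimal morphism $o\ast T\to T$ factors through $D\ast T$. Concatenating folding paths for the two factors gives an optimal folding path through $D\ast T$. Now apply Theorem~\ref{thm:graphs} and Lemma~\ref{lem:OD}.
\end{proof}

\section{Separating by generic folds}\label{sec:sep}

For disjoint finite sets $J,N$ with $|J|\geq2$ and $N\neq\emptyset$, let $U(J,N)$ be the set of hypertrees on $J\cup N$ in which some point of $N$ separates $J$. If $J\sqcup N$ is the set of types, let $U_J$ be the set of $D\in Q$ with $\bar D\in U(J,N)$. Both sets are closed under going down. The goal of this section is the following.

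\begin{thm}\label{thm:sep}
If $\Phi$ is tame and $2\leq|J|\leq n-1$, then the pair $(Q(\Phi),Q(\Phi)\cap U_J)$ is $(n-3)$--connected.
\end{thm}

We identify posets with their realisations, and write $\eta(X)\geq i$ if $X$ is $(i-2)$--connected. This is no condition for $i\leq0$, and means $X\neq\emptyset$ for $i=1$. We use the following standard facts; see \cite[Section~1]{Qui} for those on posets.
\begin{itemize}
\item Lower bounds for $\eta$ add under joins.
\item Attaching a contractible complex along a subcomplex with $\eta\geq i$ gives an $(i-1)$--connected pair.
\item Order-preserving maps $f\leq f'$ are homotopic.
\item Suppose that $L_i^+$ is obtained from $L_i$ by adding a maximum. Then $\prod L_i^+$, with its maximum removed, is homeomorphic to the join of the $L_i$. The same is true for minima.
\end{itemize}

\subsection{Merging legs at one point}
Let a group $A$ act freely on a set $\Lambda$, with $c\geq1$ orbits. Let $\Pi$ be the poset of invariant partitions whose classes meet each orbit at most once. We consider subposets $\Pi'\subset\Pi$ of two kinds.
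\begin{enumerate}[(a)]
\item Either $A$ is infinite and $\Pi'$ consists of the partitions which merge no pair from a given finite union of orbits of pairs, or $A$ is trivial and $\Pi'=\Pi$. Put $\epsilon=0$.
\item The group $A$ is trivial, and $\Pi'$ consists of the partitions in which a given set $I\subset\Lambda$, with $|I|\geq2$, is not contained in one class. Put $\epsilon=1$.
\end{enumerate}
For a graph $\Gamma$ whose vertices are orbits, let $\Pi'_\Gamma$ be the set of partitions in $\Pi'$ which have a class meeting two adjacent orbits.

\begin{lem}\label{lem:local}
If $\Gamma$ is a connected graph on all $c$ orbits, then $\eta(\Pi'_\Gamma)\geq c-1-\epsilon$.
\end{lem}
\begin{proof}
An \emph{atom} over an edge of $\Gamma$ is a partition which merges exactly one orbit of pairs, with one element in each end of the edge. In case (a) every edge has an atom in $\Pi'$, and in case (b) all but at most one edge do. This proves the lemma if $c-1-\epsilon\leq1$.

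Otherwise we use induction on $c$. Choose an orbit $x$ so that $\Gamma_0=\Gamma\setminus x$ is connected. Then $\Pi'_{\Gamma_0}$ is nonempty, for the reason just given. Add the edges at $x$ to $\Gamma_0$ one at a time. Adding an edge $e$ to a graph $\Gamma_1\supset\Gamma_0$ enlarges $\Pi'_{\Gamma_1}$ by the disjoint cones $\Pi'_{\geq a}$, where $a\in\Pi'$ runs over the atoms over $e$. Each cone is a poset of the same kind as $\Pi'$, for the set $\Lambda/a$ with $c-1$ orbits. It is attached along the subposet defined by the image of $\Gamma_1$, and this image is connected. By induction, that subposet has $\eta\geq c-2-\epsilon$. Hence $(\Pi'_\Gamma,\Pi'_{\Gamma_0})$ is $(c-3-\epsilon)$--connected.

It remains to contract any finite subposet $F\subset\Pi'_{\Gamma_0}$ inside $\Pi'_\Gamma$. For $\pi\in F$, let $\pi^0\leq\pi$ be obtained by making all elements of $x$ singletons. It still lies in $\Pi'_{\Gamma_0}$. In case (b) with $x\in I$, all $\pi^0$ lie below the partition $\{x,\Lambda\setminus x\}\in\Pi'_\Gamma$, and we are done. In all other cases there is an atom $a$ over an edge at $x$ so that $\pi^0\vee a\in\Pi'$ for all $\pi\in F$. Indeed, for trivial $A$ any such atom works. For infinite $A$ there are infinitely many atoms, and each $\pi$ excludes finitely many of them, since its classes are finite. Now $\pi\geq\pi^0\leq\pi^0\vee a\geq a$ is a contraction.
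\end{proof}

\subsection{A Morse function}
The next proposition will be used twice, once in $Q$ and once for finite hypertrees.

\begin{prop}\label{prop:morse}
Let $V=J\sqcup N$ be finite, with $|J|\geq2$ and $N\neq\emptyset$. Assume that
\begin{description}
\item[$(\ast)$] $\eta(U(J',N'))\geq|J'|+|N'|-2$ whenever $J'\subset J$, $|J'|\geq2$ and $\emptyset\neq N'\subset N$.
\end{description}
Consider one of the following two situations.
\begin{enumerate}[(a)]
\item $V$ is the set of types, $\cA=Q(\Phi)$ for a tame $\Phi$, $U=U_J$, and $\epsilon=0$.
\item $\cA\subset\HT(V)$ is the set of hypertrees in which a given point $z$ separates a given subset, $U=U(J,N)$, and $\epsilon=1$.
\end{enumerate}
Then $(\cA,\cA\cap U)$ is $(|V|-3-\epsilon)$--connected.
\end{prop}
\begin{proof}
Fix $w\in J$ and $u\in N$, and let $D\in\cA\setminus U$. In situation (a), points, blocks and legs will be those of $\bar D$. Call a block \emph{pure} if it is contained in $J$, \emph{free} if it contains at most one point of $J$, and \emph{mixed} otherwise.

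Since $D\notin U$, a path between two points of $J$ only passes through points of $J$ and blocks which are not free. So a free block $H$ has a point $q(H)$ through which all paths from $H$ to $J$ pass, and its other points lie in $N$. For a pure block $H$, let $q(H)$ be its point closest to $u$. Define
\begin{align*}
\psi(D)&=\#\{(x,v)\in V\times N: v\text{ separates }\{x,w\}\}\\
&\qquad+\#\{(x,v)\in J\times J: v\text{ separates }\{x,u\}\},\\
\mu(D)&=\sum_{H\text{ mixed}}(|H|-2).
\end{align*}
When we go up, $\psi$ does not increase and $\mu$ does not decrease. Put $h=\psi-\mu$.

We add the elements of $\cA\setminus U$ to $\cA\cap U$ in order of increasing $h$, and for equal $h$ in order of decreasing number of blocks. There are finitely many stages, and elements added at the same stage are incomparable. So $D$ is attached by coning off the join of
\[ L^+=\{D'\in\cA:D'>D,\ h(D')<h(D)\} \]
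and
\[ L^-=\{D'<D: D'\in U\text{ or }h(D')=h(D)\}. \]
Let $b$ be the number of blocks of $D$. It suffices to show that $\eta(L^+)\geq b-1-\epsilon$ and $\eta(L^-)\geq|V|-1-b$.

\smallskip
\textit{The upper link.} For each $v\in V$ define a graph $\Gamma_v$ on the legs at $v$. If $v\in N$, join the leg leading to $w$ to all other legs. If $v\in J$, join two legs if their union is mixed, and also join the leg leading to $u$ to all other legs which are not free.

These graphs are connected. This is clear for $v\in N$. For $v\in J$, some leg is not free. If there is a mixed leg, it is adjacent to all others. Otherwise, either there are both pure and free legs and every pure leg is adjacent to every free one, or all legs are pure and the leg leading to $u$ is adjacent to all others.

We claim that $D'>D$ has $h(D')<h(D)$ exactly if it merges two legs which are adjacent in some $\Gamma_v$. The value of $\psi$ drops exactly if, at some $v\in N$, the leg leading to $w$ is merged with another leg, or, at some $v\in J$, the leg leading to $u$ is merged with one which is not free. The value of $\mu$ rises exactly if some mixed block $K$ of $D'$ is a union of at least two blocks of $D$. This shows that merging adjacent legs lowers $h$. For the converse we only need to consider such a block $K$. If $K$ contains a mixed block $H$ of $D$, then $H$ is merged with another leg at some $v$. These two legs are adjacent, since for $v\in N$ the block $H$ is the leg leading to $w$. Otherwise $K$ contains a free block, as it meets $N$, and a pure block, as it contains two points of $J$. So some pure block is merged with a free one at a common point, and these are adjacent. This proves the claim.

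By \eqref{eq:intervals} we have $\cA_{\geq D}=\prod_v\Pi'_v$, where all factors are of kind (a), except for the factor at $z$ in situation (b). By the claim, $L^+$ consists of the tuples in which, for some $v$, the coordinate at $v$ lies in $(\Pi'_v)_{\Gamma_v}$. Replacing every coordinate which does not have this property by the discrete partition deformation retracts $L^+$ onto the join of the $(\Pi'_v)_{\Gamma_v}$. Lemma~\ref{lem:local} and \eqref{eq:count} give $\eta(L^+)\geq b-1-\epsilon$.

\smallskip
\textit{The lower link.} Write $D'<D$ as a tuple $(D_H)_H$ with $D_H\in\HT(H)$. Then $D'\in U$ exactly if $D_H$ lies in $L_H=U(H\cap J,H\cap N)$ for some mixed $H$.

Suppose that $D'\notin U$. Subdividing a mixed block lowers $\mu$, while subdividing any other block does not change $\mu$. If $H$ is free or pure and a point $v\neq q(H)$ separates $H$ in $D_H$, then $\psi$ rises: $v$ now separates some point of $H$ from $q(H)$, and hence from $w$ or from $u$ respectively. New separations at $q(H)$ do not contribute to $\psi$. Indeed, the branch at $q(H)$ through $H$ misses $J$ if $H$ is free, and misses $u$ if $H$ is pure.

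For a free or pure block, let $L_H$ be the set of hypertrees on $H$ in which $q(H)$, and no other point, separates $H$. We have shown that $D'\notin U$ lies in $L^-$ exactly if all mixed blocks are intact, and every other block is intact or replaced by an element of $L_H$.

Now modify any $D'\in L^-$ as follows. For mixed $H$, replace $D_H$ by the single block $H$ unless $D_H\in L_H$. For any other $H$, merge all legs of $D_H$ at each point other than $q(H)$. This map preserves the order and only moves up. It deformation retracts $L^-$ onto the join of all the $L_H$.

For mixed $H$ we have $\eta(L_H)\geq|H|-2$ by $(\ast)$. The same bound holds for the other blocks, because $L_H$ has a minimum if $|H|\geq3$. By \eqref{eq:count}, $\eta(L^-)\geq|V|-1-b$.
\end{proof}

\subsection{Finite hypertrees}
It remains to verify $(\ast)$. For $|J|=2$, the next lemma amounts to Farmer's theorem on injective words \cite{Far}.

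\begin{lem}\label{lem:finite}
If $|J|\geq2$ and $N\neq\emptyset$, then $\eta(U(J,N))\geq|J|+|N|-2$.
\end{lem}
\begin{proof}
Put $V=J\cup N$ and $U=U(J,N)$, and fix $z\in N$. Let $U_z\subset U$ be the set of hypertrees in which $z$ separates $J$. It is contractible: after merging all legs at each point other than $z$, every element lies above the hypertree with blocks $\{z,v\}$, $v\neq z$. This settles the case $|N|=1$, and we continue by induction on $|N|$.

Let $U'$ be the set of hypertrees on $V$ in which a point of $N\setminus\{z\}$ separates $J$, so that $U=U_z\cup U'$. For hypertrees in $U_z$, a point other than $z$ separates $J$ exactly if it separates $J\cup\{z\}$. Hence
\[ U_z\cap U'=U_z\cap U(J\cup\{z\},N\setminus\{z\}). \]
By induction, $(\ast)$ holds for the sets $J\cup\{z\}$ and $N\setminus\{z\}$. So Proposition~\ref{prop:morse}(b) shows that $(U_z,U_z\cap U')$ is $(|V|-4)$--connected, and therefore so is $(U,U')$. It remains to show that the inclusion $U'\to U$ is null-homotopic.

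Merging all legs at $z$ deformation retracts $U'$ onto the subposet $U''$ where $z$ has one leg. Deleting $z$, and discarding a singleton block if one arises, gives an order-preserving map $r:U''\to U(J,N\setminus\{z\})$. An element of $r^{-1}(D)$ is obtained by adding $z$ to a block of $D$, or by adding a block $\{v,z\}$. So $r^{-1}(D)$ is the tree $T_D$. Moreover, the preimage of the set of elements below $D$ deformation retracts onto $r^{-1}(D)$, by enlarging blocks to those of $D$ and keeping a block $\{v,z\}$ if there is one. By Quillen's fibre lemma \cite[Proposition~1.6]{Qui}, $r$ is a homotopy equivalence.

Fix $w\in J$. Adding the block $\{w,z\}$ is a section $s$ of $r$, so the identity of $U''$ is homotopic to $sr$. Now merge all legs of $s(D)$ at $w$ to one block $K$, and then replace $K$ by $\{w,z\}$ and $K\setminus\{w\}$. These two steps are homotopies in $U'$, and they end in the contractible set $U_z$.
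\end{proof}

Theorem~\ref{thm:sep} now follows from Proposition~\ref{prop:morse}(a) and Lemma~\ref{lem:finite}.

\section{Pushing complexes to infinity}\label{sec:push}

Fix a sequence $B_1,B_2,\dots$ in which every test subgroup occurs infinitely often.

\subsection{A criterion for arationality}

\begin{lem}\label{lem:segment}
Let $D\in Q$, and let $x,y\in P$ be distinct. Let $E$ be generated by the $G_v$ for all $v\in P$ on the segment $[x,y]$ of $T_D$. Then either $E=G$, or $E$ is a proper free factor and $D\notin U_{J(E)}$.
\end{lem}
\begin{proof}
The set $Y=E\cdot[x,y]$ is a subtree, and the stabiliser of each of its vertices lies in $E$. So $Y/E\to T_D/G$ is locally injective, and hence injective, since the target is a tree. Thus $E$ is the fundamental group of a connected subgraph of groups. If this subgraph is proper, then $E$ is a proper free factor, $J(E)$ is the set of types in the subgraph, and no other type separates $J(E)$.
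\end{proof}

\begin{prop}\label{prop:arational}
Let $D_j\in Q$ be a sequence so that $T_{D_j}$ satisfies $\Psi(D_i,B_l)$ whenever $l\leq i\leq j$, and so that $D_j\in U_{J(B_j)}$ whenever $B_j$ is a free factor. Then every projective accumulation point $T$ of the trees $T_{D_j}$ is relatively free and arational.
\end{prop}
\begin{proof}
The tree $T$ satisfies $\Psi(D_i,B_l)$ for all $l\leq i$.

\textit{The points of $P$ are distinct in $T$.} Suppose that $d_T(x,y)=0$ with $x\neq y$. Let $Z_j$ be the set of points of $P$ on the segment $[x,y]$ of $T_{D_j}$, and let $E_j$ be generated by their stabilisers. For large $j$, the constraints for $\langle g_{xy}\rangle$ show that $Z_j\subset Z_{j+1}$, and that all points of $Z_j$ coincide with $x$ in $T$. So $E_j$ fixes a point of $T$, and $E_j\neq G$. By Lemma~\ref{lem:segment}, the $E_j$ form an increasing sequence of proper free factors. It is eventually equal to some $E$, and then $D_j\notin U_{J(E)}$ for all large $j$. This is impossible, since $B_j=E$ infinitely often.

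\textit{The tree $T$ is relatively free.} Let $g$ be nonperipheral. The constraints for $\langle g\rangle$ give a point $v\in P$ with $v\in[g^{-1}v,gv]$ in $T$. We know that $gv\neq v$ in $T$. If $g$ were elliptic, both segments $[v,g^{\pm1}v]$ would begin with the segment from $v$ to the fixed set of $g$, which is a contradiction. So all elliptic elements are peripheral. As the points of $P$ are distinct, all point stabilisers are peripheral.

\textit{Proper free factors act simplicially.} We use induction on $|J(B)|$. Choose $i$ with $B_i=B$, and let $Y$ be the minimal subtree of $B$ in $T_{D_i}$. Since $D_i\in U_{J(B)}$, the tree $Y$ contains a point $v\in P\setminus P_B$. The quotient $Y/B$ is a finite tree, in which $v$ has trivial vertex group and hence valence $c\geq2$. This gives a decomposition $B=B^1\ast\dots\ast B^c$, where the $B^l$ are the stabilisers of the components of $Y\setminus Bv$ adjacent to $v$. Each $B^l$ is one of the groups $G_x$, or a proper free factor with fewer types than $B$.

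If $b=b_1\cdots b_q$ is a reduced word for this decomposition, then $v,b_1v,b_1b_2v,\dots,bv$ lie in this order on a geodesic of $T_{D_i}$. As $T$ satisfies $\Psi(D_i,B)$,
\[ d_T(v,bv)=\sum_{k=1}^q d_T(v,b_kv). \]
So the subtree of $T$ spanned by $Bv$ is obtained by gluing copies of the subtrees $T^l$ spanned by the $B^lv$ along the orbit of $v$, in the pattern of the free product. Each $T^l$ consists of the minimal subtree of $B^l$, which is simplicial by induction, and the translates of the arc joining $v$ to it. These translates have disjoint interiors, since $T$ is relatively free. Hence the $T^l$ are simplicial, and so is the minimal subtree of $B$.

\textit{The tree $T$ is not in $\OO$.} Otherwise choose distinct $x,y$ in one block of $D(T)$. The minimal subtree of the free factor $B=G_x\ast G_y$ in $T$ then meets $P$ only in $P_B$. But the point $v\notin P_B$ from the previous step lies between two points of $P_B$ in $T$.
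\end{proof}

\subsection{The limit map}

\begin{thm}\label{thm:push}
Let $K$ be a locally finite simplicial complex of dimension at most $n-3$, let $f:K\to|Q|$ be continuous, and let $\cB$ be a finite set of test subgroups. Then there is a continuous map $f_\infty:K\to\partial\GG$ with
\[ (f(x)\cdot f_\infty(x))\geq d(o,f(x))-C\quad\text{for all }x\in K. \]
If $\GG\neq\FS$, then $f_\infty(x)$ is represented by a relatively free arational tree which satisfies $\Psi(D(f(x)),B)$ for all $B\in\cB$.
\end{thm}
\begin{proof}
We may assume that $\cB$ contains the groups $\langle g_{z_1z_i}\rangle$. Let $\Psi_j(D)$ be the union of the $\Psi(D,B)$ over all $B\in\cB\cup\{B_1,\dots,B_j\}$. We construct maps $f_j:K\to|Q|$, simplicial on subdivisions $K_j$ of $K$, and write $D_j(x)=D(f_j(x))$. Let $f_0$ be a simplicial approximation of $f$, so that $D_0(x)\leq D(f(x))$.

Suppose that $f_j$ is given. For a simplex $\sigma$ of $K_j$, let $D_\sigma$ be the largest vertex of $f_j(\sigma)$, and put $\cA_\sigma=Q(\Psi_j(D_\sigma))$. Then $f_j(\sigma)\subset\cA_\sigma$, and by Lemma~\ref{lem:tame} we have $\cA_\tau\subset\cA_\sigma$ for every face $\tau$ of $\sigma$.

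If $B_{j+1}$ is cyclic, put $f_{j+1}=f_j$. Otherwise, by Theorem~\ref{thm:sep} and induction over skeleta, we can homotope $f_j$ into $U_{J(B_{j+1})}$ so that each $\sigma$ stays in $\cA_\sigma$. Let $f_{j+1}$ be a simplicial approximation of the result. It still maps each $\sigma$ into the subcomplex $\cA_\sigma\cap U_{J(B_{j+1})}$.

In both cases $D_{j+1}(x)$ satisfies $\Psi_j(D_j(x))$. By Lemma~\ref{lem:tame}, $D_j(x)$ then satisfies $\Psi_i(D_i(x))$ for all $i\leq j$. So Proposition~\ref{prop:arational} applies, and a subsequence of the trees $T_{D_j(x)}$ converges projectively to a relatively free arational tree $T_x$. This tree satisfies $\Psi_0(D_0(x))\supset\Psi_0(D(f(x)))$. By Theorem~\ref{thm:bdry}, the sequence $D_j(x)$ is unbounded in $\ZF$, and hence in $\GG$. On the other hand, Lemma~\ref{lem:align} gives
\[ (D_i(x)\cdot D_j(x))\geq d(o,D_i(x))-C\quad\text{for all }i\leq j. \]
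Together, these two facts show that $D_j(x)$ converges to a point $f_\infty(x)\in\partial\GG$, with
\begin{equation}\label{eq:shadow}
(D_i(x)\cdot f_\infty(x))\geq d(o,D_i(x))-C\quad\text{for all }i.
\end{equation}
If $\GG\neq\FS$, this point is represented by $T_x$. The case $i=0$ gives the desired inequality.

To see continuity, fix $x$ and $i$. For $x'$ near $x$ we have $D_i(x')\geq D_i(x)$, so these two vertices are within distance $C$. By \eqref{eq:shadow} and hyperbolicity,
\[ (f_\infty(x)\cdot f_\infty(x'))\geq d(o,D_i(x))-C, \]
and the right hand side tends to infinity with $i$.
\end{proof}

In particular, $\partial\GG$ is not empty.

\section{Higher connectivity}\label{sec:conn}

To fill a sphere in $\partial\GG$, we will approximate it in $|Q|$, fill it there, and push the filling back to infinity. For this we need a controlled form of the contractibility of $|Q|$.

\begin{lem}\label{lem:contract}
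A map $f:S^k\to|Q|$ whose image has diameter at most $r$ in $\GG$ extends to a map on $B^{k+1}$ whose image has diameter at most $2r+C$.
\end{lem}
\begin{proof}
Let $F$ be the finite set of elements of $Q$ which lie below some $D(f(x))$, and put $\OO_F=\bigcup_{D\in F}\OO_D$. By Lemma~\ref{lem:OD}, there is a star $o'$ within distance $C$ of $F$. For $T\in\OO_F$, let $(T_t)_{t\in[0,\infty]}$ be the canonical folding path from $o'\ast T$ to $T$. By \cite[Sections~3 and~4]{GL07} it lies in $\OO$, and $T_t$ depends continuously on $(T,t)$.

We claim that only finitely many hypertrees $D(T_t)$ occur. The edges of $o'\ast T$ embed in $T_t$ and in $T$. Call two points of $P$ \emph{neighbours} if they are consecutive on the image of such an edge in $T_t$. Then both lie on its image in $T$, so all pairs of neighbours belong to a finite union of $G$--orbits which depends only on $F$ and $o'$. The neighbour relation makes $P$, and hence each block of $D(T_t)$, into a connected graph. If $u,w$ are neighbours of $v$ within one block, then they lie in the same direction at $v$ in $T_t$, and hence in $T$. Given $v$, $u$ and $D(T)$, each orbit of ordered pairs contains at most one such pair $(v,w)$, because $G_v$ acts freely on the directions at $v$. As blocks have at most $n$ points, there are finitely many possible orbits of blocks. This proves the claim.

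Let $F'\supset F$ be the finite set of elements below some $D(T_t)$. By Theorem~\ref{thm:graphs} and Lemma~\ref{lem:OD}, it lies within distance $r+C$ of $o'$. There are continuous maps $\alpha:|F|\to\OO_F$ and $\beta:\OO_{F'}\to|F'|$ with
\[ \alpha(|Q_{\leq D}|)\subset\OO_D,\qquad\beta(\OO_D)\subset|Q_{\leq D}|. \]
Both are built by induction over the poset. For $\alpha$ we use that $\OO_D$ is contractible. For $\beta$ we use that the $\OO_D$ are closed in the metrisable space $\OO$, and that the finite cone $|Q_{\leq D}|$ is an absolute retract. By the carrier lemma, $f$ is homotopic to $\beta\alpha f$ in $|F|$. The maps $x\mapsto\beta((\alpha f(x))_t)$ form a homotopy in $|F'|$ between the constant map $o'$ and $\beta\alpha f$.
\end{proof}

\begin{lem}\label{lem:cone}
Let $Y$ be a separable metric space of finite dimension, and let $g:Y\to\partial\GG$ be continuous. There is a continuous map $F:Y\times[0,\infty)\to|Q|$ with
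\[ |d(o,F(y,t))-t|\leq C',\qquad(F(y,t)\cdot g(y))\geq t-C', \]
where $C'$ depends only on the decomposition of $G$ and on $\dim Y$.
\end{lem}
\begin{proof}
Using quasigeodesic rays, choose elements $p(y,t)\in Q$ which satisfy these inequalities with constant $C$. By hyperbolicity, every $(y,t)$ has a neighbourhood whose image under $p$ has diameter at most $C$. Refine these neighbourhoods to a locally finite open cover whose nerve has dimension at most $\dim Y+1$. Send each vertex of the nerve to a value of $p$ on the corresponding set, and extend over the skeleta by Lemma~\ref{lem:contract}. Now precompose with the map to the nerve given by a partition of unity.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:conn}]
We may assume that $g$ is not constant. Let $r$ be the infimum of the products $(g(x)\cdot g(y))$, and let $F$ be given by Lemma~\ref{lem:cone}. The image of $F(\cdot,r)$ has diameter at most $C$. By Lemma~\ref{lem:contract}, it extends over a ball $K_0$, again with diameter at most $C$. Together with $F$, this gives a map $f$ on the open ball
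\[ K=K_0\cup\left(S^k\times[r,\infty)\right), \]
which has dimension $k+1\leq n-3$. Let $f_\infty$ be given by Theorem~\ref{thm:push}. For $t\geq r$ we have
\[ (f_\infty(x,t)\cdot g(x))\geq t-C, \]
so $f_\infty$ and $g$ together define a continuous map on the closed ball. Any two points in its image have Gromov product at least $r-C$. In a visual metric, this is the desired bound on the diameter.
\end{proof}

\section{Dimension, and locally finite discs}\label{sec:dim}

From now on $\GG$ is one of $\ZS,\FF,\ZF$, and $X=\partial\GG$. We fix a visual metric $\rho$, comparable to $e^{-\kappa(\xi\cdot\xi')}$. The space $X$ is complete \cite[Section~6]{BS}, and it is separable because $Q$ is countable and coarsely dense.

A space has the \emph{locally finite $m$--discs property} if for every open cover $\mathcal{U}$ and every sequence of maps $f_i$ from $B^m$ to the space, there are maps $g_i$ whose images form a locally finite family, so that $f_i(x)$ and $g_i(x)$ always lie in a common member of $\mathcal{U}$.

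\begin{thm}[{\cite{Age,Lev,Nag}; see \cite[Section~2]{HP}}]\label{thm:char}
Suppose that a Polish space of dimension at most $m$ is $(m-1)$--connected, is locally $k$--connected for all $k<m$, and has the locally finite $m$--discs property. Then it is homeomorphic to the $m$--dimensional N\"obeling space.
\end{thm}

The theorem is usually stated for dimension exactly $m$. This makes no difference, since the other hypotheses imply strong universality in dimension $m$ \cite[Section~2]{HP}, so that the space contains an $m$--ball.

\subsection{Finite dimension}
We need two facts from \cite[Section~4]{Hor17}. First, very small trees with dense orbits have trivial arc stabilisers. Second, let $H$ be a free product of finite Kurosh rank $\rk H$, acting minimally and nontrivially on a tree with trivial arc stabilisers and elliptic peripheral subgroups. If the stabiliser $H_x$ of a point has $r$ orbits of directions at $x$, then the index inequality gives
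\begin{equation}\label{eq:index}
2\,\rk H_x+r\leq2\,\rk H.
\end{equation}

\begin{prop}\label{prop:finite}
The space $\partial\ZS$, and hence its subspace $X$, has finite dimension.
\end{prop}
\begin{proof}
For $\xi\in\partial\ZS$ let $T_\xi$ be a mixing tree as in Theorem~\ref{thm:bdry}~ii). For any triple, the set of $\xi$ so that the triple holds in $T_\xi$ is closed. Indeed, suppose that it holds in $T_{\xi_k}$ and that $\xi_k\to\xi$. By part iii) it holds in some tree over $\xi$, and by part ii) it holds in $T_\xi$.

Fix $z\in P$, and let $E_\xi$ be the stabiliser of the point $z$ of $T_\xi$. Let $X_{s,r}$ be the set of $\xi$ for which $E_\xi$ has Kurosh rank $s$ and has $r$ orbits of directions at $z$. By \eqref{eq:index}, finitely many of these sets cover $\partial\ZS$. By the addition theorem \cite{Eng}, it suffices to show that each has dimension at most $0$.

Given $\xi_0\in X_{s,r}$, put $E=E_{\xi_0}$, and choose $u_1,\dots,u_r\in P$ which represent the orbits of directions at $z$. Let $Y$ be the set of $\xi\in X_{s,r}$ so that, in $T_\xi$, the group $E$ fixes $z$, and $z\in[u_i,eu_j]$ for all $e\in E$ and $i\neq j$. Then $Y$ contains $\xi_0$ and is closed in $X_{s,r}$. Since $E$ is finitely generated, only countably many sets $Y$ arise. By the countable sum theorem \cite{Eng}, it suffices to show that $\dim Y=0$.

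For $\xi\in Y$ we have $E_\xi=E$. Otherwise $E_\xi$ would act nontrivially on $T_{\xi_0}$ with $E$ as a point stabiliser, and \eqref{eq:index} would give $\rk E<\rk E_\xi$. So $w\in P$ coincides with $z$ in $T_\xi$ exactly if $w\in P_E$, and the $u_i$ represent the $r$ orbits of directions at $z$ in $T_\xi$. Every $w\notin P_E$ lies in the direction of $eu_i$ for a unique pair $\delta_\xi(w)=(e,i)$. Lying in the same direction at $z$ is the failure of a triple, and hence an open condition on $\xi$. Therefore $\xi\mapsto\delta_\xi$ is a continuous map from $Y$ to a countable product of discrete spaces. We show that it is an embedding.

Suppose that $\delta_{\xi_k}\to\delta_\xi$, and let $T'$ be a projective accumulation point of the $T_{\xi_k}$. Every triple with middle point in $Gz$ which holds in $T_\xi$ holds in $T_{\xi_k}$ for large $k$, and hence in $T'$. Let $a,b,c,e\in Gz$ be such that $[a,c]$ and $[b,e]$ are disjoint in $T_\xi$. Since $T_\xi$ is mixing, the bridge between these segments contains a point of $Gz$. This point lies on both $[a,b]$ and $[c,e]$, in $T_\xi$ and hence in $T'$. So $[a,b]$ and $[c,e]$ are not disjoint in $T'$.

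It follows that $d_{T_\xi}+d_{T'}$ satisfies the four point condition on $Gz$. So the sum of the two length functions is the length function of an $\mathbb{R}$--tree, and $T'$ is compatible with $T_\xi$ \cite[Appendix~A]{GL17}. By Theorem~\ref{thm:bdry}, $\partial T'=\xi$. As this holds for every accumulation point $T'$, continuity of $\partial$ gives $\xi_k\to\xi$.
\end{proof}

\subsection{The sharp bound}
By Proposition~\ref{prop:finite}, we can apply Lemma~\ref{lem:cone} to the identity of $X$. We fix the resulting map $F:X\times[0,\infty)\to|Q|$.

\begin{prop}\label{prop:dim}
We have $\dim X\leq n-3$.
\end{prop}
\begin{proof}
Since $\dim(X\times[0,1])=\dim X+1$ \cite{Mor}, it suffices to show that $\dim(X\times[0,1])\leq n-2$. Let $\mathcal{W}$ be an open cover of the product. By compactness of $[0,1]$, there is a $1$--Lipschitz function $\varepsilon:X\to(0,1]$ so that every box
\[ \{(\xi',s'):\rho(\xi,\xi')<\varepsilon(\xi),\ |s-s'|<\varepsilon(\xi)\} \]
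lies in a member of $\mathcal{W}$. For a large number $L$, put $R(\xi)=L/\varepsilon(\xi)$ and
\[ h(\xi,s)=F(\xi,(1+s)R(\xi)). \]
The preimages under $h$ of the open stars of the vertices of $|Q|$ form an open cover of multiplicity at most $n-1$. We show that it refines $\mathcal{W}$.

Suppose that $(\xi,s)$ and $(\xi',s')$ lie in one such preimage, and write $R=R(\xi)$ and $R'=R(\xi')$. Their images under $h$ are within distance $C$ in $\GG$, so
\[ |(1+s)R-(1+s')R'|\leq C,\qquad\rho(\xi,\xi')\leq Ce^{-\kappa R}. \]
Since $R\geq L$, for large $L$ the second bound gives $\rho(\xi,\xi')\leq R^{-2}<\varepsilon(\xi)$. Hence $|1/R-1/R'|\leq R^{-2}/L$, which implies $|R-R'|\leq1$. The first bound now gives $|s-s'|\leq(C+2)/R<\varepsilon(\xi)$. So the preimage lies in the box around $(\xi,s)$.
\end{proof}

\subsection{Proof of the main theorem}

\begin{prop}\label{prop:discs}
The space $X$ has the locally finite $(n-3)$--discs property.
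\end{prop}
\begin{proof}
Let $\mathcal{U}$ and $f_i:B^{n-3}\to X$ be given. For a continuous function $R:X\to[0,\infty)$, put
\[ f_i'(x)=F(f_i(x),R(f_i(x))). \]
Enumerate the pairs of distinct points of $P$. Apply Theorem~\ref{thm:push} to $f'_i$, with $\cB$ consisting of the groups $\langle g_{uw}\rangle$ for the first $i$ pairs $u,w$, and call the resulting map $g_i$. Then
\begin{equation}\label{eq:close}
(f_i(x)\cdot g_i(x))\geq R(f_i(x))-C.
\end{equation}
As $C$ does not depend on $R$ or on $i$, we can choose $R$ so that $f_i(x)$ and $g_i(x)$ always lie in a common member of $\mathcal{U}$.

Suppose that the images of the $g_i$ do not form a locally finite family. Then, along a subsequence, there are points $x_i$ with $g_i(x_i)\to\xi\in X$. The numbers $R(f_i(x_i))$ are bounded. Otherwise, along a further subsequence on which they tend to infinity, \eqref{eq:close} would give $f_i(x_i)\to\xi$, contradicting the continuity of $R$. So the vertices $D_i=D(f'_i(x_i))$ form a bounded subset of $\GG$.

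Let $T_i$ be the tree representing $g_i(x_i)$ which is given by Theorem~\ref{thm:push}. By Theorem~\ref{thm:bdry}~iii), after rescaling and passing to a subsequence, the $T_i$ converge to a tree $T$ over $\xi$. Since $T_i$ is relatively free, $d_{T_i}$ is a metric on $P$, and $D_i\ast T_i\in\OO_{D_i}$ is defined. By \eqref{eq:star}, its metric agrees with $d_{T_i}$ on the first $i$ pairs. So $D_i\ast T_i$ also converges to $T$. It therefore converges to $\xi$ in $\ZS$, and hence in $\GG$. But by Lemma~\ref{lem:OD} it stays within distance $C$ of $D_i$, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Theorem~\ref{thm:conn}, the nonempty Polish space $X$ is $(n-4)$--connected, and locally $k$--connected for all $k\leq n-4$. Propositions~\ref{prop:dim} and~\ref{prop:discs} give the remaining hypotheses of Theorem~\ref{thm:char} for $m=n-3$.
\end{proof}

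\end{document}
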